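\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{theorem}{section} \numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}

\title{On Watkins' conjecture for modular abelian varieties}
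\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The analogue of Watkins' conjecture for a newform quotient $A$ of $J_0(N)$ predicts that $2^{\rank A(\Q)}$ divides the modular degree of $A$. For squarefree $N$, and in every dimension, we prove that it divides the product of the modular degree and the discriminant of the coefficient ring of the newform. So the prediction holds whenever this discriminant is odd. If in addition $A$ has no rational point of order $2$, we prove that the order of the whole $2$-Selmer group divides the modular degree.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

Let $f=\sum a_nq^n$ be a newform of weight $2$ on $\Gamma_0(N)$, and let $A$ be the optimal quotient of $J_0(N)$ attached to it. The polarization
\[ A^\vee\rightarrow J_0(N)\rightarrow A \]
has degree $m_A^2$, and $m_A$ is called the \emph{modular degree}. When $A$ is an elliptic curve, $m_A$ is the degree of $X_0(N)\to A$, and Watkins \cite[Conjecture~4.1]{Wat} conjectured that
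\begin{equation}\label{eq:W}
2^{\rank A(\Q)}\mid m_A .
\end{equation}
Dummigan and Krishnamoorthy \cite{DK} raised the question of \eqref{eq:W} for $A$ of any dimension. That question is the subject of this paper.

For elliptic curves of odd modular degree, \eqref{eq:W} was studied by Calegari and Emerton \cite{CE}, Yazdani \cite{Yaz}, and Kazalicki and Kohen \cite{KK}. Kazalicki and Slijep\v{c}evi\'c \cite{KS} proved it for curves of prime conductor, rank $2$ and root number $1$. Families with a rational point of order $2$ are treated in \cite{EP} and \cite{CP}. In higher dimension, Yazdani restricted the levels at which the congruence number can be odd. Dummigan \cite{Dum} for elliptic curves, and Dummigan and Krishnamoorthy \cite{DK} in any dimension, deduced \eqref{eq:W}, under some conditions on $A$, from a hypothetical $2$-adic isomorphism between a deformation ring and a Hecke algebra. Our results are unconditional and put no bound on the rank or the dimension.

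Let $\OO_f=\Z[a_1,a_2,\dots]$, let $F$ be its fraction field, and let $d=[F:\Q]=\dim A$. Put $r=\dim_FA(\Q)\otimes\Q$, so that $\rank A(\Q)=dr$. For a prime $\lambda\mid2$ of $F$, let $O$ be the completion of $\OO_F$ at $\lambda$. The $f$-eigenspace $L$ of $H_1(X_0(N),O)$ is free of rank $2$. The intersection number $\eta_\lambda$ of a basis of $L$ is the cohomological congruence number of $f$ at $\lambda$. Our main result is the following.

\begin{theorem}\label{thm:1}
Let $N$ be squarefree. Then $2^r\mid\eta_\lambda$ for every $\lambda\mid 2$, and
\[ 2^{\rank A(\Q)}\mid m_A\cdot\disc(\OO_f). \]
In particular, \eqref{eq:W} holds if $\disc(\OO_f)$ is odd.
\end{theorem}

The case $d=1$ is Watkins' conjecture for semistable curves. The discriminant accounts for the congruences between $f$ and its own conjugates, which contribute to $\eta_\lambda$ but not to $m_A$. We do not know whether it can be removed, and we do not treat levels with a square factor.

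If the representation modulo $\lambda$ is reducible, we compare a descent in the style of Mazur \cite{Maz} with the powers of $2$ coming from the Atkin--Lehner involutions, sharpening the estimates of \cite{DK} and \cite{CP}. If it is irreducible, we start from Dummigan's squaring map \cite{Dum}, but we use the resulting classes as obstructions in a reciprocity law, as in the method of Flach \cite{Fl}. They are paired with derivations of a Hecke algebra attached to $g$ auxiliary primes, chosen in the spirit of Wiles \cite{Wi}; see \cite{KP} for recent bounds on adjoint Selmer groups by means of such primes. The key point is that the $g\times g$ minors of these derivations are divisible by $\eta_\lambda^{g-1}$. The derivations are modelled on the derived Hecke operators of \cite{HV}, and the estimate for the minors was suggested by the congruence modules of Iyengar, Khare and Manning \cite{IKM}.

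We now fix the notation. From here on $N$ is squarefree with $\omega$ prime factors, of which $\omega'$ are odd. We write $G$ for the absolute Galois group of $\Q$, $G_v\supset I_v$ for decomposition and inertia groups, and $c$ for complex conjugation. Fix $\lambda$, put $\eta=\eta_\lambda$, and let $\varpi$, $k$ and $K$ be a uniformizer, the residue field and the fraction field of $O$.

Let $A\to B$ be the isogeny with $H_1(B,\Z)=\OO_F\cdot H_1(A,\Z)$. Let $T$ be the $\lambda$-adic Tate module of $B$ and $V=T\otimes K$. Denote by $\rho$ the action of $G$ on $T$, by $\bar\rho$ its reduction modulo $\varpi$, and by $\langle-,-\rangle$ the determinant pairing $T\times T\to O(1)$. There is a natural surjection $\phi:H_1(X_0(N),O)\to T$. Poincar\'e duality identifies $T$ with the dual lattice of $L$, so
\[ \phi(L)=\eta T. \]

For a prime $\ell\mid N$, the variety $B$ has purely toric reduction, and the torus gives a saturated line $T_\ell^+\subset T$. We put $V^+_\ell=T^+_\ell\otimes K$. The group $G_\ell$ acts on $T/T^+_\ell$ by an unramified character of order at most $2$. Let $\Phi_\ell$ be the group of $\F_\ell$-rational components of the N\'eron model. Then $\Phi_\ell\otimes_{\OO_F}O$ is cyclic, and it vanishes if $\ell$ is odd and $\bar\rho$ ramifies at $\ell$. The Kummer class in $H^1(G_\ell,T/2)$ of a point on the identity component comes from a class in $H^1(G_\ell,T^+_\ell/2)$, which is unramified if $\ell$ is odd.

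We call $\lambda$ \emph{ordinary} if $a_2\in O^\times$; this includes the case of even $N$. If $N$ is odd and $\lambda$ is ordinary, $T_2^+$ denotes the line given by the multiplicative part of $B[\lambda^\infty]$ over $\Z_2$. If $\lambda$ is not ordinary, $\bar\rho|_{G_2}$ has no nonzero unramified subquotient.

If $\bar\rho$ is not absolutely irreducible, its constituents are characters of odd order unramified outside $2$, hence trivial. We call this the \emph{reducible case}. Otherwise $\bar\rho$ ramifies at some odd prime $\ell_0\mid N$, because by Tate \cite{Ta} no irreducible representation $G\to \mathrm{SL}_2(\overline{\F}_2)$ is unramified outside $2$.

The numbers $\eta_\lambda$ are related to the modular degree as follows.

\begin{proposition}\label{prop:degree}
The product $\prod_{\lambda\mid2}\mathrm{N}_{F_\lambda/\Q_2}(\eta_\lambda)$ divides $m_A\disc(\OO_f)$ in $\Z_2$.
\end{proposition}
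\begin{proof}
Extend scalars to the integers $O'$ of a large finite extension of $\Q_2$. Each embedding $\sigma$ of $F$ gives $L_\sigma\subset T_\sigma$ and $\eta_\sigma$, and
\[ \textstyle\bigoplus L_\sigma\subset H_1(A^\vee,O')\subset H_1(A,O')\subset\bigoplus T_\sigma . \]
We measure indices by determinants over $O'$. The two outer inclusions are dual, so they have the same index $I$, and $\prod\eta_\sigma=m_AI$ up to a unit. If the residue field of $O'$ is large, some $x,y\in H_1(A,O')$ project to a basis of every $T_\sigma$. Their span over $\OO_f\otimes O'$ has index $\disc(\OO_f)$ in $\bigoplus T_\sigma$. Hence $I\mid\disc(\OO_f)$.
\end{proof}

In the last section we show that the rank can be replaced by the $2$-Selmer rank, and that its contribution adds to that of the primes dividing $N$. (When $\disc(\OO_f)$ is odd, the isogeny $A\to B$ has odd degree, so $\Phi_\ell[2]$ is the same for $A$ and $B$.)

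\begin{theorem}\label{thm:2}
Let $N$ be squarefree, $\disc(\OO_f)$ odd and $A(\Q)[2]=0$. Then $\#\Sel_2(A/\Q)$ divides $m_A$. Moreover,
\[ 2^{d(\omega-1)}\,\#\Sel_2(A/\Q)\ \Big|\ m_A\prod_{\ell\mid N}\#\Phi_\ell[2]. \]
\end{theorem}

\section{Proof of the main Theorem: the reducible case}

We will show that $r\le\omega-1$ in the reducible case, and that $2^{\omega-1}\mid\eta$ whenever $r>0$.

\begin{proposition}\label{prop:descent}
In the reducible case, $r\le\omega-1$.
\end{proposition}
\begin{proof}
Factor $B\to B/B[\lambda]$ into two $\OO_F$-linear isogenies, each having the trivial Galois module $k$ as kernel. Let $C_1,C_2\subset\Hom(G,k)$ be their cokernels on rational points. Comparing the lengths of kernels and cokernels gives $r=\dim C_1+\dim C_2-2$. Since the inertia groups generate $G$,
\[ r+2\le\sum_p\big(\dim C_1|_{I_p}+\dim C_2|_{I_p}\big). \]
Primes not dividing $2N$ contribute nothing. For $\ell\mid N$, one of the two isogenies is an isomorphism on $T^+_\ell$, and so on the uniformizing torus. It is then surjective on $\Q_\ell^{ur}$-points, and its classes are unramified. Thus $\ell$ contributes at most $1$ if it is odd, and at most $2$ if $\ell=2$. If $N$ is odd, $\lambda$ is ordinary, and over $\Z_2$ one kernel is \'etale and the other is $\mu_2\otimes k$. The first gives unramified classes and the second gives classes of units, so $2$ contributes at most $1$. In both cases the sum is at most $\omega+1$.
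\end{proof}

Let $X=X_0(N)$, let $W\cong(\Z/2)^\omega$ be its group of Atkin--Lehner involutions, and let $\varepsilon:W\to\{\pm1\}$ give their eigenvalues on $f$. Let $\varphi:X\to B$ be the natural map with $\varphi(\infty)=0$, so that $\varphi(wx)=\varepsilon(w)\varphi(x)+\varphi(w\infty)$. By the Manin--Drinfeld theorem $\varphi(w\infty)$ is a torsion point. Its $\lambda$-part $p_w\in V/T$ satisfies $p_{ww'}=p_w+\varepsilon(w)p_{w'}$.

\begin{proposition}\label{prop:cusps}
Assume that $r>0$. Then $p_{w_N}=0$, and if $N$ is even then all $p_w$ vanish. Moreover, let $\ell\mid N$, and let $x\in X(\overline{\Q}_\ell)$ be a cusp or a point of ordinary reduction. If $\varphi(x)$ is torsion, its $\lambda$-part lies in $V_\ell^+/T_\ell^+$.
\end{proposition}
\begin{proof}
By Kolyvagin and Logachev \cite{KL}, the $L$-functions of $f$ and its conjugates vanish at $1$. Hence $\varphi(w_N\infty)=0$. The map $\varphi$ extends to a map from the smooth locus of the Deligne--Rapoport model over $\Z_\ell$ to the N\'eron model of $B$. This locus is the complement of the supersingular points. Its special fibre has two components, which contain $\infty$ and $w_N\infty$. So both map to the identity component, and the last assertion follows.

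Let $N$ be even, let $\pi:X\to X_0(N/2)$ be the natural map, and put $Z=(w_e\infty)-(\infty)$ with $e$ odd. The divisor $\pi^*\pi_*Z=Z+2w_2Z$ maps to zero in $B$, since $f$ is new. Hence $(1\pm2)p_{w_e}=0$, so $p_{w_e}=0$. These $w_e$ and $w_N$ generate $W$.
\end{proof}

Let $\Pi$ be the group of lifts of elements of $W$ to the universal cover $\tilde X$ of $X(\mathbb{C})$. Stabilizers of points in $W$ are cyclic, so they have order at most $2$. Call a point \emph{special} if it is fixed by some $w$ with $\varepsilon(w)=-1$. For each $W$-orbit of special points choose one point of $\tilde X$ above it, and let $\Sigma\subset\Pi$ be the set of involutions fixing the chosen points.

\begin{proposition}\label{prop:cup}
Let $a,b:\Pi\to O(\varepsilon)$ be cocycles. The cup product of their restrictions to $\pi_1(X)$ satisfies
\[ (a\cup b)[X]\equiv2^{\omega-1}\sum_{\gamma\in\Sigma}a(\gamma)b(\gamma)\pmod{2^\omega}. \]
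\end{proposition}
\begin{proof}
Triangulate $X/W$ so that the branch points are pairwise nonadjacent vertices. Order the vertices with the branch points first, and lift the triangulation to $X$ and $\tilde X$. There is a function $\tilde a$ on the vertices of $\tilde X$ with $\tilde a(\gamma x)=\varepsilon(\gamma)\tilde a(x)+a(\gamma)$ which takes values in $O$ away from the special points. Indeed, $a$ vanishes on involutions with $\varepsilon=1$. At a special point fixed by $\gamma$ its value is $a(\gamma)/2$. Choose $\tilde b$ in the same way.

The cup product is the oriented sum of $(\tilde a(x_1)-\tilde a(x_0))(\tilde b(x_2)-\tilde b(x_1))$ over the triangles $[x_0,x_1,x_2]$ of $X$. This is $2^\omega$ times the sum over the triangles of $X/W$. A term lies in $O$ unless $x_0$ is special. The terms in which $x_0$ is the special point fixed by $\gamma$ add up, modulo $O$, to $\pm\frac12a(\gamma)(\tilde b(\gamma y)-\tilde b(y))$ for a neighbour $y$ of $x_0$. This is $\frac12a(\gamma)b(\gamma)$ modulo $O$.
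\end{proof}

\begin{proposition}\label{prop:AL}
If $r>0$, then $2^{\omega-1}\mid\eta$.
\end{proposition}
\begin{proof}
Lift $\varphi$ to $\tilde\varphi:\tilde X\to H_1(B,\R)$. For $\gamma\in\Pi$ the difference $\tilde\varphi(\gamma x)-\varepsilon(\gamma)\tilde\varphi(x)$ is a constant in $H_1(B,\Q)$; let $\mu(\gamma)$ be its image in $V$. Then $\mu$ is a cocycle that agrees with $\phi$ on $\pi_1(X)$, and $\mu(\gamma)\equiv p_w\pmod T$ when $\gamma$ lifts $w$.

If $\varepsilon$ is trivial or $\varepsilon(w_N)=-1$, put $u=0$. Otherwise choose $w_0$ with $\varepsilon(w_0)=-1$ and $u\in V$ with $2u\equiv p_{w_0}$. In all cases the values of $\mu'=\mu-(1-\varepsilon)u$ are, modulo $T$, of the form $p_w$ with $\varepsilon(w)=1$. These points are killed by $2$, and they span a cyclic module by Proposition~\ref{prop:cusps}. Choose a basis $e_1,e_2$ of $T$ and $\kappa\mid2$ such that $e_1/\kappa$ generates this module. Then
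\[ \mu'=\kappa^{-1}b\,e_1+a\,e_2 \]
with cocycles $a,b:\Pi\to O(\varepsilon)$. The two coordinates of $\phi$ are Poincar\'e dual to a basis of $L$, so $(a\cup b)[X]$ is $\kappa\eta$ up to a unit. By Proposition~\ref{prop:cup}, it suffices to show that $\sum_\Sigma a(\gamma)b(\gamma)\equiv0\pmod\kappa$.

We may assume that $\kappa$ is not a unit, so that $N$ is odd. We group the terms according to the image $w_e\in W$ of $\gamma$. The residue of $b(\gamma)$ modulo $\kappa$ depends only on $e$, and it is zero for $e=N$. Suppose that $e\ne N$ and choose $\ell\mid N/e$. The fixed points of $w_e$ have complex multiplication by $\Q(\sqrt{-e})$, in which $\ell$ splits, so they are ordinary at $\ell$. The fixed point of $\gamma$ maps to a torsion point with $\lambda$-part $\mu(\gamma)/2$. Thus for two such elements $\gamma,\gamma'$, Proposition~\ref{prop:cusps} gives
\[ \mu(\gamma)-\mu(\gamma')\in T\cap(V^+_\ell+2T)=T^+_\ell+2T\subset Oe_1+\kappa T. \]
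The last inclusion holds because $e_1/\kappa\in V^+_\ell+T$. So $a(\gamma)$ modulo $\kappa$ also depends only on $e$.

Finally, the number of fixed points of $w_e$ is
\[ \big(h(-4e)+h(-e)\big)\prod_{\ell\mid N/e}\Big(1+\Big(\frac{-e}{\ell}\Big)\Big), \]
where $h$ is the class number and $h(-e)=0$ for $e\equiv1\pmod4$ (see \cite{Ogg}). For $e\equiv3\pmod 4$ the first factor is $2h(-e)$ or $4h(-e)$. In either case genus theory shows that the number is divisible by $2^\omega$. Each orbit has $2^{\omega-1}$ points. So each group has an even number of terms, and its sum vanishes modulo $\kappa$.
\end{proof}

\section{Proof of the main Theorem: the irreducible case}

Now let $\bar\rho$ be absolutely irreducible, and let $G'\subset G$ be the subgroup fixing $\Q(\mu_{2^\infty})$. The restriction $\bar\rho|_{G'}$ is semisimple, and its image contains an element of order $2$ coming from $I_{\ell_0}$. Hence it is absolutely irreducible too.

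For a compact modular or Shimura curve $Y$, let $H(Y)$ be the localization of $H_1(Y,O)$ at the maximal ideal given by $\bar\rho$ in the Hecke algebra away from $2$ and the level. Put $H(M)=H(X_0(M))$. This localization kills the \emph{Eisenstein} modules, those on which $T_p=p+1$ for almost all $p$. We use the Albanese action of correspondences.

Over a localized Hecke algebra $R$ there is a representation $\rho_R:G\to\mathrm{GL}_2(R)$, unique up to conjugation, in which Frobenius at $p$ has trace $T_p$ and determinant $p\langle p\rangle$ \cite{Car}. For an $R$-module $P$ we write
\[ P^\natural=R^2\otimes_RP, \]
with $G$ acting through $\rho_R$ on the first factor only. The action of $R[G]$ on $H(Y)$ factors through its quotient $M_2(R)$. So $H(Y)=H_0(Y)^\natural$ for an $R$-module $H_0(Y)$, functorially.

Suppose that a finite $2$-group $\Delta$ acts freely on $Y(\mathbb{C})$, compatibly with the Hecke correspondences. In the Cartan--Leray spectral sequence only the row of degree one survives localization. So $H(Y)/\varpi$ has no $\Delta$-homology in large degree, and
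\begin{equation}\label{eq:free}
H(Y)\text{ is free over }O[\Delta],\qquad H(Y)_\Delta=H(Y/\Delta).
\end{equation}

All our curves are semistable at $2$. Let $H^\mu(Y)\subset H(Y)$ be the Tate module of the multiplicative part of the $2$-divisible group of the Jacobian over $\Z_2$, the toric part included. It is saturated and $G_2$-stable, and up to a Tate twist it is the localization of $H^1_{\text{\'et}}(Y_{\overline{\F}_2},O)$. Put $\Gamma=\langle c\rangle$ if $N$ is odd and $\Gamma=\langle c\rangle\times\langle w_2\rangle$ if $N$ is even.

\begin{proposition}\label{prop:free}
The module $H(N)$ is free over $O[\Gamma]$. If $\lambda$ is ordinary, so is $H^\mu(N)^\natural$.
\end{proposition}
\begin{proof}
The image under $\bar\rho$ of any coset of $G'$ spans $M_2(k)$. So there are primes $p\equiv7$ and $p'\equiv3\pmod8$, not dividing $N$, with $a_p,a_{p'}\in O^\times$. The degeneracy maps satisfy $\pi_{2*}\pi_1^*=T_p$, so our modules are direct summands of those of level $Npp'$. Let $M$ be the odd part of $Npp'$. It suffices to treat level $M$ with the group $\langle c\rangle$, and level $2M$ with the group $\langle c,w_2\rangle$.

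Let $S$ be the Shimura curve of discriminant $2\ell_0$ and level $M/\ell_0$. On $S$ or on $X_0(2M)$, a fixed point of $w_2$ gives a square root of $-1$ or $-2$ in the Eichler order, and a fixed point of $cw_2$ gives a square root of $2$. The level structures at $p$ and $p'$ exclude these. On $S$ the involution $c$ has no fixed point either. So $H(S)$ is free over $O[c,w_2]$ by \eqref{eq:free}.

Let $Y$ be $X_0(M)$ or $X_0(2M)/w_2$. A noncuspidal real point of $Y$ lies on the geodesic fixed by an integral matrix of trace $0$ and determinant $-1$, and this geodesic ends at cusps. Hence the group $\pi_0(\mathrm{Jac}(Y)(\R))=H^1(\langle c\rangle,H_1(Y,\Z))$ is generated by cuspidal divisors, and it is Eisenstein. So $H^1(\langle c\rangle,H(Y))=0$. The Herbrand quotient of $H(Y)$ is $1$, so $H(Y)$ is free over $O[c]$. By \eqref{eq:free} for $\langle w_2\rangle$, Nakayama's lemma and a comparison of ranks, $H(2M)$ is free over $O[c,w_2]$. This proves the first assertion.

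Now let $\lambda$ be ordinary. Call an $R$-module $P$ \emph{acyclic} if the Tate cohomology $\hat H^*(\langle c\rangle,P^\natural)$ vanishes. If two terms of a short exact sequence are acyclic, so is the third. As $R$-modules $H(Y)\cong H_0(Y)^2$, so $H(M)$ and $H(2M)$ are acyclic. Put $H^{e}=H(M)/H^\mu(M)$. This is the Tate module of the \'etale quotient, since $\bar\rho|_{G_2}$ is reducible.

Suppose that $a_2\not\equiv1\pmod\varpi$, so that $N$ is odd. A Frobenius element at $2$ acts on $H^e$ by the unit root $\alpha$ of $x^2-T_2x+2$, and on $H^\mu(M)$ by $\alpha^{-1}$ times an element of $\Z_2^\times$. The difference of these operators is invertible, because $\alpha$ is residually $a_2^{\pm1}$. So $H^\mu(M)$ is an $R$-direct summand of $H(M)$. It is therefore acyclic, as required.

Suppose that $a_2\equiv1\pmod\varpi$. Let $H^t\subset H^{f}\subset H(2M)$ be the toric and finite parts at $2$ \cite{SGA}. The quotient $\X=H(2M)/H^f$ is the localized group of divisors of degree zero on the supersingular points. The monodromy pairing is diagonal with weights $\frac12\#\mathrm{Aut}$. These are odd, since no automorphism of order $4$ preserves a subgroup of order $p$. The degree quotient is Eisenstein, so the pairing gives $\X\cong H^t$.

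By Ribet \cite[Theorem~4.1]{Ri2}, the character group of $\mathrm{Jac}(S)$ at $\ell_0$ is isomorphic to the kernel of the two degeneracy maps from the character group of $J_0(2M)$ at $2$ to that of $J_0(2M/\ell_0)$. The isomorphism respects the Hecke operators, and $w_2$ up to sign. Since $H(2M/\ell_0)=0$, it gives $\X\cong H(S)/H(S)^{I_{\ell_0}}$. For a generator $\tau$ of tame inertia at $\ell_0$, the matrix $\rho_R(\tau)-1$ has determinant zero and a unit entry. So this quotient is isomorphic to $H_0(S)$. Therefore
\begin{equation}\label{eq:shimura}
(H^t)^\natural\cong\X^\natural\cong H(S)\quad\text{is free over }O[c,w_2].
\end{equation}

The map $\pi_*=(\pi_{1*},\pi_{2*}):H(2M)\to H(M)^2$ is surjective, since before localization its cokernel is Eisenstein (Ihara's lemma, \cite[Theorem~4.3]{Ri1}). So $\ker\pi_*$ is acyclic. The map induced on $H^f/H^t$ reduces in characteristic $2$ to the endomorphism $\left(\begin{smallmatrix}1&\mathrm{Fr}\\ \mathrm{Fr}&1\end{smallmatrix}\right)$ of $J_0(M)^2$. This is bijective on the multiplicative part. On the \'etale part it is injective, with cokernel $H^e/(\mathrm{Fr}^2-1)$. The snake lemma gives
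\[ 0\to H^t\to\ker\pi_*\to\X\to H^e/(\mathrm{Fr}^2-1)\to0 . \]
So the last term is acyclic, and $\mathrm{Fr}^2-1$ acts bijectively on the finite groups $\hat H^*(\langle c\rangle,(H^e)^\natural)$. It is also topologically nilpotent, because $\bar\rho|_{G_2}$ is unipotent. Hence these groups vanish. So $H^e$ and $H^\mu(M)$ are acyclic, which settles level $M$. Level $2M$ follows from \eqref{eq:shimura} and the exact sequence
\[ 0\to H^t\to H^\mu(2M)\to H^\mu(M)^2\to0, \]
in which $w_2$ exchanges the two factors on the right.
\end{proof}

We turn to the Selmer group. Let $\Sel\subset H^1(G,T/2)$ be the $\lambda$-part of $\Sel_2(B/\Q)$. Let $\Sel^0$ consist of the classes in $\Sel$ which, at each $\ell\mid N$, come from a point on the identity component. For $x\in T/2$ define $\mathrm{sq}(x)\in\End(T/2)$ by $y\mapsto\langle x,y\rangle x$. This is Dummigan's squaring map, and it satisfies
\begin{equation}\label{eq:sq}
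\mathrm{sq}(x+x')=\mathrm{sq}(x)+\mathrm{sq}(x')+\langle x,x'\rangle .
\end{equation}
A \emph{lift} of a cocycle $x:G\to T/2$ is a cocycle $s:G\to\End(T/2)$, unramified outside $2N$, such that $s(\sigma)-\mathrm{sq}(x(\sigma))$ is scalar for all $\sigma$.

\begin{proposition}\label{prop:detect}
Suppose that $\Sel^0$ contains a free $O/2$-module of rank $m$, and put $g=m+\omega'-1$. There are lifts $s_1,\dots,s_g$ of cocycles with classes in $\Sel^0$, and elements $\sigma_1,\dots,\sigma_g\in G'$ with $\bar\rho(\sigma_i)\ne1$ and $\tr\rho(\sigma_i)\ne\pm2$, such that the matrix
\[ \Psi=\big(\tr(s_j(\sigma_i)\rho(\sigma_i))\big)_{j,i} \]
is invertible over $O/2$.
\end{proposition}
\begin{proof}
Let $x$ represent a class in $\Sel$. At each finite place, the Kummer image in $H^1(G_v,T)$ is isotropic for $\langle-,-\rangle$ \cite[3.8, 3.11]{BK}. So $x\cup x\in H^2(G,O/2)$ has trivial invariants at all finite places, and it vanishes by class field theory. If $x\cup x$ is the coboundary of $\psi$, then $\mathrm{sq}(x)+\psi$ is a cocycle by \eqref{eq:sq}. For $p\nmid2N$ its restriction to $I_p$ is a scalar character, which we remove by adding a multiple of the quadratic character of conductor $p$. So $x$ has a lift.

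Take lifts of a basis of the free module. Add to them the scalar characters $\chi_\ell$ of $\Q(\sqrt\ell)$, for the odd $\ell\mid N$, which are lifts of $0$. The basis stays independent in $H^1(G,T/\varpi)$, since multiplication by $2/\varpi$ factors through reduction modulo $\varpi$. The map $\mathrm{sq}$ gives a Frobenius-semilinear isomorphism $T/\varpi\to\mathfrak{sl}_2(k)/k$, and $T/\varpi$ has no invariants. Hence our $m+\omega'$ cocycles, together with $\chi_{-1}$ and $\chi_2$, are independent in $H^1(G,\mathfrak{sl}_2(k))$.

The map from this group to $H^1(G,M_2(k))$ has kernel of dimension at most $1$. The kernel of the further restriction to $G'$ is $\Hom(G/G',k)$, which is spanned by $\chi_{-1}$ and $\chi_2$. So $g$ of our cocycles, say $s_1,\dots,s_g$, are independent in $H^1(G',M_2(k))$.

Let $s$ be a $k$-linear combination of their reductions such that $\tr(s(\sigma)\bar\rho(\sigma))=0$ for all $\sigma\in G'$ with $\bar\rho(\sigma)\ne1$. These $\bar\rho(\sigma)$ span $M_2(k)$, because the elements of $\bar\rho(G')$ span it and have sum zero. Replacing $\sigma$ by $\sigma_0\sigma$ shows that $s(\sigma_0)=0$ for $\sigma_0\in G'\cap\ker\bar\rho$. Thus $(1+\epsilon s)\bar\rho$, where $\epsilon^2=0$, has the same trace as $\bar\rho$ on $G'$. The two are conjugate by \cite[Th\'eor\`eme~1]{Car}, so $s|_{G'}$ is a coboundary and the combination is trivial. Therefore some choice of $\sigma_i$ with $\bar\rho(\sigma_i)\ne1$ makes $\Psi$ invertible.

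These conditions on $\sigma_i$ are open. Since $\rho$ is absolutely irreducible and its image contains a nontrivial unipotent element, open subgroups of $G'$ have Zariski dense image in $\mathrm{SL}_2$. So we can also arrange that $\tr\rho(\sigma_i)\ne\pm2$.
\end{proof}

Fix these data, let $n$ be a large integer, and put $O_n=O/2^n$. We write $\approx$ for congruence modulo $2^{n-C}$, where $C$ is independent of $n$. By Chebotarev's theorem there are distinct primes $q_i\nmid2N$ with $q_i\equiv1\pmod{2^{n+2}}$, and Frobenius elements $\mathrm{Fr}_i$ at $q_i$, such that
\[ s_j(\mathrm{Fr}_i)=s_j(\sigma_i),\qquad\rho(\mathrm{Fr}_i)\equiv\rho(\sigma_i)\pmod{2^n}. \]
Put $Q=\prod q_i$. From now on $R$ is the localized Hecke algebra of level $\Gamma_0(N)\cap\Gamma_1(Q)$, with the operators $w_\ell$ for $\ell\mid N$ adjoined. Here $w_\ell$ divides an elliptic curve by its marked subgroup of order $\ell$ and carries along the point of order $Q$. These operators commute with $G$, with each other and with the Hecke operators, and $w_\ell^2=\langle\ell\rangle$. Let $\theta:R\to O$ be the character of $f$, and let $\p$ be its kernel. We choose bases so that $\theta\circ\rho_R=\rho$, and so that $e_1$ spans $T_2^+$ in the ordinary case.

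To keep track of the ordinary filtration we use the following device. A \emph{pair} $\bP=(P',P)$ consists of two $R$-modules and a linear map $(b_1,b_2):P'\to P^2=P^\natural$. Pairs form an abelian category. Let $\bO=(O,O)$ with $b_1=1$ and $b_2=0$. In the ordinary case let $\bH(Y)$ be the pair given by $H^\mu(Y)\subset H_0(Y)^\natural$. Otherwise let $\bH(Y)=(H_0(Y),H_0(Y))$ with $b_1=1$ and $b_2=0$. Put $\bH=\bH(X_0(N))$.

In the ordinary case $\phi$ maps $H^\mu(N)$ into $T^+_2$, and $H^\mu(N)$ contains the corresponding line of $L$ because it is saturated. So in both cases the inclusion of $L$ and the map $\phi$ give morphisms of pairs
\[ \bO\xrightarrow{\ \iota\ }\bH\xrightarrow{\ \phi\ }\bO,\qquad\phi\iota=\eta. \]

Let $\Delta_i$ be the quotient of $\F_{q_i}^\times$ of order $2^n$, and let $Y_i\to X_0(Nq_i)$ be the corresponding cover. Automorphisms of generalized elliptic curves act on the marked subgroup of order $q_i$ by twelfth roots of unity, which are trivial in $\Delta_i$. So $\Delta_i$ acts freely on $Y_i$, both in characteristic $0$ and in characteristic $2$. Thus \eqref{eq:free} applies to $H(Y_i)$. It also holds for $H^\mu(Y_i)$, by the same argument with the Hochschild--Serre spectral sequence of the special fibre.

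Choose $\tau_i\in I_{q_i}$ acting on $\mu_{q_i}$ by a generator $\delta_i$ of $\F_{q_i}^\times$. Tensoring $\bH(Y_i)$ with $O_n[y]/(y^2)$ along $\langle\delta_i\rangle\mapsto1+y$ gives an extension of $\bH(X_0(Nq_i))/2^n$ by itself. We pull it back by $\pi_1^*$ and push it out by $\pi_{2*}$, where $\pi_1,\pi_2:X_0(Nq_i)\to X_0(N)$ are given by $z\mapsto z$ and $z\mapsto q_iz$. The result is an extension
\[ 0\to\bH/2^n\to\bE_i\to\bH/2^n\to0 . \]
Pulling back further by $\iota$ and pushing out by $\phi$ gives an extension $\phi\bE_i\iota$ of $\bO/2^n$ by itself. In it $b_1$ is an isomorphism, so we may identify both modules with $O_n[\epsilon]$, where $\epsilon^2=0$. Then $R$ acts by $\theta+\epsilon D_i$ and $b_2=\epsilon\xi_i$, for a derivation $D_i:R\to O_n$ and an element $\xi_i\in O_n$. We call $(D_i,\xi_i)$ the \emph{invariants} of the extension.

In the ordinary case all the maps used above are $G_2$-equivariant on $H^\mu$ and on $H$. So the line spanned by $e_1+\epsilon\xi_ie_2$ is stable under $G_2$. That is, $(D,\xi)=(D_i,\xi_i)$ satisfies
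\begin{equation}\label{eq:ord}
D(\rho_R(\sigma)_{21})=\xi\,\big(\rho(\sigma)_{11}-\rho(\sigma)_{22}\big)\qquad(\sigma\in G_2).
\end{equation}
Any derivation $D$ defines a cocycle $z_D(\sigma)=D(\rho_R(\sigma))\rho(\sigma)^{-1}$.

\begin{proposition}\label{prop:residue}
We have $z_{D_i}(\tau_i)\approx\eta\,\rho(\sigma_i)$, and $z_{D_j}(\tau_i)=0$ for $j\ne i$.
\end{proposition}
\begin{proof}
The second assertion holds because $Y_j$ has good reduction at $q_i$. For the first we drop the index, and put $Z=z_D(\tau)$ and $\Theta=\rho(\mathrm{Fr})$. Suppose that $t\in\p$ acts on $H(Y)$ as $(\langle\delta\rangle-1)t'$ for a Hecke operator $t'$. Then by construction $D(t)=\phi\pi_{2*}t'\pi_1^*\iota$. Since $\det\rho_R(\tau)=\langle\delta\rangle$ and $\pi_{2*}\pi_1^*=T_q$, we get $\tr Z=\eta a_q=\eta\tr\Theta$.

On $H(Y)$ we have
\[ \tr\rho_R(\tau\mathrm{Fr})-\tr\rho_R(\mathrm{Fr})=(\langle\delta\rangle-1)\big(\tr\rho_R(\mathrm{Fr})-U_q\big). \]
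Indeed, both sides vanish on forms with trivial character. For a form with nontrivial character, the representation of $G_q$ is a sum of two characters, one of which is unramified and sends Frobenius to $U_q$ \cite[Theorem~3.1(e)]{DDT}. As $\pi_{2*}U_q=q\pi_{1*}$, we obtain in $O_n$
\[ \tr(Z\Theta)=\eta\big(a_q^2-q(q+1)\big)=\eta\tr\Theta^2 . \]
Thus $Z-\eta\Theta$ is orthogonal to $1$ and $\Theta$ for the trace form.

The relation $\mathrm{Fr}\,\tau\,\mathrm{Fr}^{-1}=\tau^q$ in tame inertia shows that $Z$ commutes with $\Theta$. Since $\Theta$ is not scalar modulo $\varpi$, it follows that $Z\in O_n[\Theta]$. The trace form on this ring has discriminant $(\tr\rho(\sigma))^2-4$, a nonzero element of $O$ independent of $n$. Hence $Z\approx\eta\Theta$.
\end{proof}

In a suitable basis $\rho(c)=\left(\begin{smallmatrix}1&\beta\\0&-1\end{smallmatrix}\right)$ with $\beta\mid2$. The primitive eigenvectors of $c$ are then $e_+=(1,0)$ and $e_-=(1,-2/\beta)$. Put $\gamma=2^{\omega-\omega'}\beta$. Let $\mathcal{D}$ be a lift to $O$ of the matrix with $g$ rows whose columns are $(\xi_i)_i$ and the $(D_i(t))_i$, where $t$ runs over an $O$-basis of $\p$.

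\begin{proposition}\label{prop:minors}
We have $\gamma\mid\eta$. If $g\ge1$ and $n$ is large, every $g\times g$ minor of $\mathcal{D}$ is divisible by $\gamma\eta^{g-1}$.
\end{proposition}
\begin{proof}
Each $q_i$ is $1$ modulo $8$, so $2\equiv h^2\pmod Q$ for some $h$. For even $N$, we let the second generator of $\Gamma$ act on $R$-modules by $\varepsilon(w_2)w_2\langle h\rangle^{-1}$. This is an involution in $R$ on which $\theta$ is $1$. For an $R$-module $P$, let $\cN P$ be the image of the norm of $\Gamma$ on $P^\natural$. We apply this functor to both terms of a pair.

By Proposition~\ref{prop:free}, $\cN\bE_i$ is an extension of $\cN\bH/2^n$ by itself, and $\cN\bH$ consists of all the $\Gamma$-invariants. So $\iota_1=e_+\otimes\iota$ maps $\bO$ to $\cN\bH$. On the other hand $\cN O=\gamma Oe_+$, so $\cN\phi=\gamma e_+\otimes\phi_1$ for a morphism $\phi_1:\cN\bH\to\bO$. Hence
\[ \eta_1:=\phi_1\iota_1=\eta/\gamma\in O . \]
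Moreover, $(D_i,\xi_i)$ is $\gamma$ times the invariants of $\phi_1(\cN\bE_i)\iota_1$. To see this, note that the invariants are computed by lifting $\iota_1(1)$, applying $t\in\p$ or $b_2$, and then applying $\phi_1$. After multiplication by $\gamma$ the last map becomes $1\otimes\phi$, and the result is the same for any lift in $\bE_i^\natural$. So it suffices to prove that each minor $\delta$ formed from the new invariants is $\approx$ a multiple of $\eta_1^{g-1}$.

By multiplicity one, a fixed nonzero multiple of the projector of $H(N)\otimes K$ onto the $f$-eigenspace lies in the algebra generated by the $T_p$ with $p\nmid2NQ$. By Chebotarev's theorem this algebra does not depend on $Q$. So there is $t_0\in R$ acting on $\cN\bH$ as $\eta'\iota_1\phi_1$, where $\eta'\ne0$ is independent of $n$. Note that $\theta(t_0)=\eta'\eta_1$.

If the columns of $\delta$ come from $t_1,\dots,t_g$, let $\mathcal{K}(\bP)$ be the Koszul cochain complex of $t_1,\dots,t_g$ on $P$. If they come from $\xi,t_2,\dots,t_g$, let $\mathcal{K}(\bP)$ be the total complex of the map $b_2$ between the Koszul complexes of $t_2,\dots,t_g$ on $P'$ and on $P$. In both cases $\mathcal{K}$ is an exact $R$-linear functor to complexes in degrees $0,\dots,g$. So $\cN\bE_i$ gives an $R$-linear connecting map $\partial_i$ of degree one on $H^*(\mathcal{K}(\cN\bH/2^n))$.

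The complex $\mathcal{K}(\bO/2^n)$ is the exterior algebra of $O_n^g$ with zero differential. By naturality, $\phi_1\partial_i\iota_1$ is the connecting map of $\phi_1(\cN\bE_i)\iota_1$, which is exterior multiplication by the $i$th row of the minor. Going from degree $0$ to degree $g$, we find in $O_n$
\begin{align*}
\pm\eta'^{\,g-1}\delta&=\eta'^{\,g-1}(\phi_1\partial_1\iota_1)\cdots(\phi_1\partial_g\iota_1)\\
&=\phi_1\partial_1t_0\partial_2t_0\cdots t_0\partial_g\iota_1=(\eta'\eta_1)^{g-1}\,\phi_1\partial_1\cdots\partial_g\iota_1 .
\end{align*}
Cancelling $\eta'^{\,g-1}$ gives the claim.
\end{proof}

The last ingredient is a computation of local invariants. We pair $\End(T/2)$ with itself by the trace, and write $\inv_v:H^2(G_v,O/2)\cong O/2$.

\begin{proposition}\label{prop:local}
Let $D:R\to O_{n'}$ be a derivation, with $n'$ large in terms of $N$. In the ordinary case assume that \eqref{eq:ord} holds for some $\xi\in O_{n'}$. Let $z$ be the reduction of $z_D$ modulo $2$, and let $s$ be a lift of a cocycle $x$ with class in $\Sel^0$. Then $\inv_v(s\cup z)=0$ for every prime $v\nmid Q$, and
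\[ \inv_\infty(s\cup z)=u\,\zeta, \]
where $u\in O$ depends only on $x$, and $\zeta\in(2/\beta)O$ depends only on $D$.
\end{proposition}
\begin{proof}
At primes not dividing $2NQ$ both classes are unramified. Let $v\mid2N\infty$. The trace of $z$ is $D$ applied to the diamond character. On $G_v$ this character takes values in squares of units of $R$, since $\langle\ell\rangle=w_\ell^2$, $\langle2\rangle=\langle h\rangle^2$ and $\langle-1\rangle=1$. So $\tr z=0$ on $G_v$.

By \eqref{eq:sq}, the pairing $(x,z)\mapsto\tr(\mathrm{sq}(x)z)=\langle x,zx\rangle$ between $T/2$ and matrices of trace zero is additive in both variables. Write $x\star z$ for the resulting cup product. Then $s\cup z=x\star z$ on $G_v$.

\emph{The case $v=\ell$ odd.} Use a basis whose first vector $e$ spans $T^+_\ell$. We may take $x=\chi e$ for an unramified character $\chi:G_\ell\to O/2$. Then $x\star z=\chi^2\cup z_{21}$. The lower left entry of $z_D$ is a cocycle with values in $O_{n'}(-1)$, so its restriction to $I_\ell$ is killed by $\ell^2-1$. For large $n'$ it therefore vanishes modulo $2$. The cup product of two unramified classes is zero.

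\emph{The case $v=\infty$.} We may take $x(c)=u_0e_-$ with $u_0\in O$. Indeed, a real point is represented by $y\in H_1(B,\R)$ with $(c-1)y\in H_1(B,\Z)$, and its Kummer cocycle sends $c$ to $(c-1)y$ modulo $2$. Put $Z=D(\rho_R(c))$. The invariant is the value of the cup product at $(c,c)$, which is $u_0^2\langle e_-,Ze_-\rangle$. In the basis that defines $\beta$, the equations $\tr\rho_R(c)=0$ and $\det\rho_R(c)=-1$ give $2Z_{11}+\beta Z_{21}=0$. Hence $\langle e_-,Ze_-\rangle\equiv Z_{21}\equiv0\pmod{2/\beta}$.

\emph{The case $v=2$.} In the ordinary case, \eqref{eq:ord} allows us to change $z$ by the coboundary of a matrix of trace zero so that $z_{21}=0$ on $G_2$. If $N$ is even, we may take $x$ with values in $T_2^+/2$, and then $x\star z=0$.

Let $N$ be odd, and let $T_\epsilon=(O/2)[\epsilon]^2$ with the action $(1+\epsilon z)\rho$. This module is a quotient of a sum of copies of $R^2$. In turn, $R^2$ embeds in a sum of copies of the Tate module of a Jacobian with good reduction at $2$. So $T_\epsilon$ has a finite flat model over $\Z_2$.

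Suppose that $\lambda$ is ordinary. Then $x\star z=x_2^2\cup z_{12}$. Here $x_2$ is the image of $x$ in the \'etale quotient, so $x_2^2$ is an unramified class. The class $z_{12}$ has coefficients in the dual unramified module. Over $\Z_2^{ur}$ the model of $T_\epsilon$ is killed by $2$, and it is an extension of a constant group by a power of $\mu_2$. So $T_\epsilon$ splits over an extension of $\Q_2^{ur}$ generated by square roots of units. Hence $z_{12}|_{I_2}$ is a Kummer class of units. Such classes are orthogonal to unramified classes.

Suppose that $\lambda$ is not ordinary. Then the models of $T_\epsilon$ and $T/2$ are connected with connected dual. Over $\Z_2$ such models are unique, and maps of generic fibres extend to them \cite[3.3.2, 3.3.5]{Ray}. For a finite flat group scheme over $\Z_2$, flat $H^2$ vanishes, and flat $H^1$ is orthogonal to flat $H^1$ of the Cartier dual \cite[III.1]{Mil}. So $x|_{G_2}$ lifts to a flat cocycle $\tilde x=x+\epsilon x'$ with values in $T_\epsilon$. The determinant pairing on $T_\epsilon$ is $G_2$-invariant because $\tr z=0$, so $\tilde x\cup\tilde x=0$ in cohomology. Now
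\[ x'(\sigma\sigma')=x'(\sigma)+\sigma x'(\sigma')+z(\sigma)\sigma x(\sigma'). \]
Therefore the coboundary of $\sigma\mapsto\langle x(\sigma),x'(\sigma)\rangle$ is
\[ \big[\langle x'(\sigma),\sigma x(\sigma')\rangle+\langle x(\sigma),\sigma x'(\sigma')+z(\sigma)\sigma x(\sigma')\rangle\big]+\langle\sigma x(\sigma'),z(\sigma)\sigma x(\sigma')\rangle . \]
The bracket is the coefficient of $\epsilon$ in $\tilde x\cup\tilde x$, and the last term represents $x\star z$. Hence $x\star z=0$. (This is an infinitesimal form of the formula for self cup products in \cite{PR}.)
\end{proof}

Let $\nu$ be the number of primes $\ell\mid N$ with $\Phi_\ell\otimes_{\OO_F}O=0$. The prime $\ell_0$ shows that $\nu\ge1$.

\begin{proposition}\label{prop:main}
If $\Sel$ contains a free $O/2$-module of rank $e$, then $2^{e+\nu-1}\mid\eta$.
\end{proposition}
\begin{proof}
The quotient $\Sel/\Sel^0$ embeds in a sum of $\omega-\nu$ cyclic modules. So $\Sel^0$ contains a free $O/2$-module of rank $m\ge e-\omega+\nu$. We prove that $2^{m+\omega-1}\mid\eta$. With $g=m+\omega'-1$, this says that $2^g\gamma/\beta\mid\eta$. For $g=0$ it follows from $\gamma\mid\eta$. So let $g\ge1$, and take $n$ large.

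By the Smith normal form there are $U=(u_{ji})\in\mathrm{GL}_g(O)$ and $d_1,\dots,d_g\in O$ such that $d_j$ divides the $j$th row of $U\mathcal{D}$, and $\prod d_j$ generates the ideal of $g\times g$ minors of $\mathcal{D}$. By Proposition~\ref{prop:minors},
\begin{equation}\label{eq:dj}
\gamma\eta^{g-1}\mid d_1\cdots d_g .
\end{equation}

Fix $j$. By Proposition~\ref{prop:residue}, the cocycle of $\sum_iu_{ji}D_i$ has value $\approx u_{ji}\eta\rho(\sigma_i)$ at $\tau_i$. Some $u_{ji}$ is a unit, so $d_j\mid\eta$. Hence
\[ (D,\xi)=d_j^{-1}\sum_iu_{ji}(D_i,\xi_i) \]
is well defined modulo $2^n/\eta$. The map $D$ is a derivation, and in the ordinary case $(D,\xi)$ satisfies the linear equation \eqref{eq:ord}. The reduction $z$ of $z_D$ modulo $2$ satisfies
\[ z(\tau_i)=\alpha_{ji}\,\rho(\sigma_i),\qquad\alpha_{ji}=u_{ji}\eta/d_j . \]

Let $s$ be one of $s_1,\dots,s_g$. It is unramified at $q_i$, so
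\[ \inv_{q_i}(s\cup z)=\tr\big(s(\mathrm{Fr}_i)z(\tau_i)\big)=\alpha_{ji}\tr\big(s(\sigma_i)\rho(\sigma_i)\big). \]
The local invariants of $s\cup z$ have sum zero. Proposition~\ref{prop:local} therefore shows that the vector $\alpha_j=(\alpha_{ji})_i$ satisfies
\[ \Psi\alpha_j\in2O^g+(2/\beta)O\,\mathbf{u}. \]
Here we have lifted $\Psi$ to $\mathrm{GL}_g(O)$, and $\mathbf{u}\in O^g$ does not depend on $j$. The determinant of any $g$ vectors in the module on the right is divisible by $2^g/\beta$. Hence $2^g/\beta$ divides $\det(\alpha_{ji})$, which is $\eta^g/(d_1\cdots d_g)$ up to a unit. By \eqref{eq:dj} this divides $\eta/\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We may assume that $r>0$. In the reducible case, Propositions~\ref{prop:descent} and~\ref{prop:AL} give $2^r\mid\eta_\lambda$. In the irreducible case, $\Sel$ contains $B(\Q)\otimes_{\OO_F}O/2$, and so it contains a free $O/2$-module of rank $r$. Since $\nu\ge1$, Proposition~\ref{prop:main} gives $2^r\mid\eta_\lambda$ again. Taking norms and multiplying over all $\lambda\mid2$, we conclude from Proposition~\ref{prop:degree} that $2^{dr}\mid m_A\disc(\OO_f)$.
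\end{proof}

\section{The proof of Theorem \ref{thm:2}}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Since $\disc(\OO_f)$ is odd, the prime $2$ is unramified in $F$ and the isogeny $A\to B$ has odd degree. Since $A(\Q)[2]=0$, no $\lambda\mid2$ is in the reducible case. Let $k_\lambda$ be the residue field, and let $e_\lambda$ be the dimension over $k_\lambda$ of the $\lambda$-part of $\Sel_2(A/\Q)$. Let $\nu_\lambda\ge1$ be the number $\nu$ attached to $\lambda$. Propositions~\ref{prop:degree} and~\ref{prop:main} give
\[ \prod_{\lambda\mid2}(\#k_\lambda)^{e_\lambda+\nu_\lambda-1}\ \Big|\ m_A . \]
Both assertions follow, because $\prod_\lambda\#k_\lambda=2^d$ and
\[ \prod_\lambda(\#k_\lambda)^{e_\lambda}=\#\Sel_2(A/\Q),\qquad\prod_\lambda(\#k_\lambda)^{\omega-\nu_\lambda}=\prod_{\ell\mid N}\#\Phi_\ell[2].\qedhere \]
\end{proof}

\begin{remark}
The powers of $2$ in both theorems are attained. The quotient of $J_0(67)$ on which $w_{67}=1$ is a surface with $\disc(\OO_f)=5$, rank $2$ and $m_A=4$. The elliptic curve $y^2+y=x^3+x$ of conductor $91$ has rank $1$, trivial component groups and modular degree $4$.
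\end{remark}

\end{document}
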